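\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Ric{\operatorname{Ric}}
\def\tr{\operatorname{tr}}
\def\reg{\mathrm{reg}}
\def\p{\partial}
\numberwithin{equation}{section}

\begin{document}
\title[A gap theorem]{\bf An optimal gap theorem under nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a complete K\"ahler manifold with nonnegative Ricci curvature whose universal cover has maximal volume growth. We prove that $M$ is Ricci flat if the average of the scalar curvature over concentric balls of radius $r$ is $o(r^{-2})$ along one sequence of radii. In particular, a manifold of maximal volume growth with one Ricci flat tangent cone at infinity is Ricci flat, as conjectured by G. Liu. The volume hypothesis is optimal in every complex dimension at least three: we construct counterexamples whose volume ratio tends to zero as slowly as one wishes.
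\end{abstract}

\section{Introduction}

Write $V_o(r)$ for the volume of the ball $B_o(r)$ and $\mathcal S$ for the scalar curvature. Ni \cite{Ni} established the following gap theorem.

\begin{theorem}\label{ni}
A complete noncompact K\"ahler manifold $M^m$ ($m=\dim_\C M$) with nonnegative bisectional curvature is flat if, for some $o\in M$,
\begin{equation}\label{decay}
\liminf_{r\to\infty}\frac{r^2}{V_o(r)}\int_{B_o(r)}\mathcal S\,d\mu=0 .
\end{equation}
\end{theorem}

This line of results goes back to Mok, Siu and Yau \cite{MSY}, who assumed a pointwise decay of $\mathcal S$ and {\it maximal volume growth}, that is, $V_o(r)\ge v r^{2m}$ for some $v>0$. Ni and Tam \cite{NT} treated averages under an additional growth condition. Ni and Niu \cite{NN} later weakened the curvature hypothesis to the nonnegativity of both the Ricci and the orthogonal bisectional curvature.

Liu \cite[Conjecture 2]{Liu} conjectured that $\Ric\ge0$ and (\ref{decay}) already force $\Ric\equiv0$. Flatness cannot be expected, because of the Eguchi--Hanson metric. He proved the conjecture when the volume growth is almost that of $\C^m$, and when it is maximal and the full curvature tensor decays quadratically. Pang \cite{Pang} settled the case of compactly supported Ricci curvature. Our main result needs no upper bound on the curvature and allows any volume ratio $v>0$.

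\begin{theorem}\label{main}
Let $M^m$ be a complete noncompact K\"ahler manifold with $\Ric\ge0$ whose universal cover has maximal volume growth. If (\ref{decay}) holds for some $o\in M$, then $M$ is Ricci flat.
\end{theorem}

If the holomorphic sectional curvature is also nonnegative, then $M$ is flat, since $\mathcal S$ is a positive multiple of its average. The rate $r^{-2}$ cannot be improved, as the product of $\C^{m-1}$ with a smoothed two-dimensional cone shows.

Following \cite{Liu}, call a tangent cone {\it Ricci flat} if, outside a closed set of real codimension four, it is a smooth Ricci flat K\"ahler manifold with a nonzero parallel pluricanonical form. The next statement is the rigidity predicted in \cite[Conjecture 1]{Liu}.

\begin{corollary}\label{cone}
Let $M$ be a complete K\"ahler manifold with $\Ric\ge0$ and maximal volume growth. If one tangent cone at infinity is Ricci flat, then so is $M$.
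\end{corollary}

In Theorem \ref{ni} no volume hypothesis is needed. Under $\Ric\ge0$ it cannot be relaxed at all.

\begin{theorem}\label{example}
Let $m\ge3$ and let $\varepsilon(r)$ be any positive function tending to zero as $r\to\infty$. There is a complete K\"ahler manifold $M^m$ with $\Ric\ge0$ and $\Ric\not\equiv0$ which satisfies (\ref{decay}) and has $V_o(r)\ge\varepsilon(r)r^{2m}$ for all large $r$.
\end{theorem}

Thus Liu's Conjecture 2 holds under maximal volume growth, and fails without it from dimension three on. We have not been able to decide the remaining case, that of surfaces whose universal cover has smaller volume growth. Also, the examples give decay only along a sequence of radii.

We now explain the method. The proofs in \cite{Ni,NN} use that the Hodge--Laplace heat flow preserves positive $(1,1)$-forms, which is not available here. The proof in \cite{Liu} uses the monotonicity of $\int\Ric^m$ to show that all tangent cones are Ricci flat, and this is where the curvature decay enters. It then applies two ideas of Donaldson and Sun \cite{DS}: the degrees of homogeneous holomorphic functions on a Ricci flat cone are algebraic numbers, and a gap in these degrees yields a three-annulus lemma.

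We use the same two ideas, but do not need the first step. We show that a gap in the degrees which persists between two radii $r<R$ gives a relative monotonicity estimate in the spirit of \cite{Ni}, with a constant independent of $R/r$. Hence the tangent cones remain Ricci flat as long as the gap persists. Their degrees then remain algebraic, so they cannot drift, and the gap never closes. The existence of local holomorphic functions and the complex structure of the cones are quoted from Liu and Sz\'ekelyhidi \cite{LS1,LS2} and from the recent preprint of Dai and Liu \cite{DL}.

The proof of Theorem \ref{example} is independent of this. The examples are toric threefolds with infinitely many divisors. At a sequence of scales the Ricci form concentrates along a divisor of very small volume. The geometry there was suggested by the metrics of Apostolov and Cifarelli \cite{AC}, although we do not use them.

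\section{Holomorphic functions on the tangent cones}

We write $dd^c=\sqrt{-1}\p\bar\p$, $\Delta=\tr dd^c$ and $\mathcal S=\tr\Ric$. Theorem \ref{main} is elementary for $m=1$. In this section and the next, $m\ge2$, $\Ric\ge0$ and $V_o(r)\ge vr^{2m}$. Put $B(r)=B_o(r)$ and let $\|f\|_r^2$ be the average of $|f|^2$ over $B(r)$. For a holomorphic map $\Phi$ to any $\C^k$, the Bochner formula and the mean value inequality give
\begin{equation}\label{grad}
\sup_{B(r)}\big(|\Phi|+r|\nabla\Phi|\big)\le C(m)\|\Phi\|_{2r}.
\end{equation}

Every sequence $r_i\to\infty$ has a subsequence along which $M_i=(M,r_i^{-2}g,o)$ converges, together with its volume measure, to a metric cone $(X,\mu)$ \cite{CC}. We pass to further subsequences without comment. Let $\mathsf r$ be the distance to the vertex. We quote five results.

\smallskip
(A) (\cite[Theorem 1.1]{DL}.) There are $c_0>0$ and $k_0$, depending on $m,v$, such that for all large $r$ there is a holomorphic map $H:B(2r)\to\C^{k_0}$ of generic rank $m$ with $H(o)=0$, $|H|\le1$, and $|H|\ge c_0$ on $\p B(r)$.

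(B) (\cite[Theorem 1.4, Proposition 2.4]{LS1}.) There is a dense open set $\mathcal U\subset X$ containing all points with Euclidean tangent cone. Near each of its points, holomorphic charts of $M_i$ converge to a chart of $X$, and the K\"ahler forms $\omega_i$ have uniformly convergent potentials.

(C) (\cite[Theorem 1.6, Proposition 15.2]{DL}.) The continuous functions which are holomorphic on $\mathcal U$ make $X$ a normal complex space. The set $X\setminus\mathcal U$ lies in a countable union of proper analytic subsets. Locally there is an effective $\mathbb Q$-divisor making $X$ a klt pair. In particular $X$ has rational singularities.

(D) (\cite{LS2}.) $X$ is an affine variety whose ring is spanned by the homogeneous holomorphic functions. The Reeb field $J(\mathsf r\p_{\mathsf r})$ generates a compact torus of holomorphic isometries fixing the vertex. Consequently a holomorphic function on a ball about the vertex is a sum of homogeneous functions, and different degrees are orthogonal.

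(E) (\cite{MaSY,DS}; for log terminal cones in general see \cite{LX} and \cite[Appendix A]{LWX}.) Suppose such an affine cone is log terminal, $\mathsf r^2$ is plurisubharmonic, and $dd^c\mathsf r^2$ is a smooth K\"ahler metric on $X_\reg$ with volume form $|\sigma|^{2/N}$, where $\sigma$ is a homogeneous trivialization of $NK_X$. Then the Reeb field minimizes the normalized volume, and the degrees of all homogeneous holomorphic functions are algebraic numbers.

\smallskip
By (\ref{grad}) and (C), bounded sequences of holomorphic functions on $M_i$ subconverge to holomorphic functions on $X$. The converse also holds. Results of this type are found in \cite{DS,DL}; we derive the form we need from (A).

\begin{lemma}\label{lift}
If $f$ is holomorphic on $X$ and $\varrho>0$, then $f$ is a uniform limit of holomorphic functions on the balls $B(\varrho)\subset M_i$.
\end{lemma}

\begin{proof}
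Apply (A) at a radius $\varrho'\gg\varrho$ of $M_i$. We get maps $H_i\to H$, with $|H_i|<c_0/4$ on $B(2\varrho)$ by (\ref{grad}). The domain $\Omega_i=B(\varrho')\cap\{|H_i|<c_0/2\}$ is weakly pseudoconvex. The map $H$ is proper from $B(\varrho')\cap\{|H|<c_0\}$ to the ball of radius $c_0$, and it is finite because $X$ is affine.

Let $Z$ be the analytic set where $X$ is singular or $H$ is not an immersion. Since $\dim H(Z)<m$, there is a holomorphic function $D$ on a slightly smaller ball, with $|D|\le1$, which vanishes on $H(Z)$ and for which $\{D\circ H=0\}$ is nowhere dense. The weak Harnack inequality for the superharmonic functions $-\log|D\circ H_i|$ shows that this set is $\mu$-null.

For large $T$ put $\phi=T^{-1}\log|D|^2$. Cover the compact set $\{|H|\le c_0/2,\ \phi\circ H\ge-3\}$ by finitely many open sets $U_\alpha$ on which $H$ is an embedding and $f=F_\alpha\circ H$ with $F_\alpha$ holomorphic. Choose nonnegative cut-off functions of the form $\chi_\alpha\circ H$, compactly supported in $U_\alpha$, with positive sum on that set. On $\Omega_i$ define
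$$
g_i=\zeta(\phi(H_i))\,\frac{\sum\chi_\alpha(H_i)F_\alpha(H_i)}{\sum\chi_\alpha(H_i)} .
$$
Here the $\alpha$-th terms are taken on the part of $M_i$ close to $U_\alpha$ and extended by zero, and $\zeta$ is $0$ on $(-\infty,-2]$ and $1$ on $[-1,\infty)$.

Let $\psi=|H_i|^2+\tau(\phi(H_i))$, where $\tau$ is a fixed smooth convex function, constant on $(-\infty,-3]$, with $\tau''\ge1$ on $[-2,-1]$. This weight is plurisubharmonic and uniformly bounded. On overlaps $F_\alpha(H_i)-F_\beta(H_i)\to0$. Therefore the norm of $\bar\p g_i$ with respect to $dd^c\psi$ is at most $o(1)+C\mathbf 1_{\{\phi(H_i)\le-1\}}$, with $C$ independent of $T$.

Since $\Ric\ge0$, the $L^2$ estimate \cite{De} gives $v_i$ with $\bar\p v_i=\bar\p g_i$ and
$$\limsup_{i\to\infty}\int_{\Omega_i}|v_i|^2\le C\mu\{|H|\le c_0/2,\ \phi\circ H\le-1\}.$$
The right side tends to zero as $T\to\infty$. A diagonal sequence of the holomorphic functions $g_i-v_i$ converges to $f$ in $L^2(B(2\varrho))$, hence uniformly on $B(\varrho)$ by (\ref{grad}).
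\end{proof}

We shall measure the Ricci form only against holomorphic maps. For $0<\theta\le1$ let
$$
\mathfrak m(r,\theta)=\sup_\Phi\int_{B(\theta r)}\Ric\wedge(dd^c|\Phi|^2)^{m-1},
$$
where $\Phi$ ranges over the holomorphic maps from $B(2r)$ to the unit ball of any $\C^k$. By (\ref{grad}),
\begin{equation}\label{mS}
\mathfrak m(r,1)\le Cr^{2-2m}\int_{B(r)}\mathcal S\,d\mu .
\end{equation}

\begin{lemma}\label{alg}
If $\mathfrak m(r_i,\theta)\to0$ for some $\theta>0$, then the degrees of the homogeneous holomorphic functions on $X$ are algebraic.
\end{lemma}

\begin{proof}
We verify the hypotheses of (E), beginning with the measure. Let $x\in X_\reg$ with $\mathsf r(x)<\theta$. Choose a holomorphic map $z:X\to\C^m$ which is a coordinate system near $x$, and lifts $z_i\to z$ by Lemma \ref{lift}. For a small ball $\mathbb B$ about $z(x)$, the part $U_i$ of $z_i^{-1}(\mathbb B)$ close to $x$ maps properly to $\mathbb B$. The degree is one, as one sees in a chart of (B) at a nearby point of $\mathcal U$. So $z_i$ is biholomorphic over the complement of an analytic subset of $\mathbb B$ of codimension at least two.

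The push-forward of the volume of $U_i$ is therefore $e^{-h_i}d\lambda$, where $d\lambda$ is Lebesgue measure, $h_i$ is plurisubharmonic on $\mathbb B$, and $dd^ch_i$ is the push-forward of $\Ric$. By hypothesis the mass of $dd^ch_i$ tends to zero. Moreover $h_i\le C$ by (\ref{grad}), and $\int e^{-h_i}d\lambda\le C$. Hence $h_i$ converges in $L^1_{\rm loc}$ to a pluriharmonic function $h$, and $e^{-h_i}\to e^{-h}$ in $L^1_{\rm loc}$ by \cite[Theorem 0.2]{DK}. Thus $\mu=e^{-h}d\lambda$. By dilation, $\mu$ defines a flat Hermitian metric on the canonical bundle of all of $X_\reg$.

Next we show that its holonomy is finite. Let $Y\to X$ be a resolution in which the complement of $X_\reg$ is a divisor $\bigcup E_j$. A class in $H^1(X_\reg,\Z)$ has winding numbers $n_j$ about the $E_j$, and $\sum n_j[E_j]=0$ in $H^2(Y,\Z)$. By the negativity lemma all $n_j$ vanish, so the class extends to $Y$. A nowhere vanishing holomorphic function on $Y$ descends to the contractible space $X$, so it has a logarithm. Hence $H^1(Y,\Z)$ injects into $H^1(Y,\mathcal O)$, which is zero because $X$ is affine with rational singularities.

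It follows that the finitely generated group $H_1(X_\reg,\Z)$ is finite. So $\mu=|\sigma|^{2/N}$ for a parallel section $\sigma$ of some $NK_{X_\reg}$. It is unique up to a scalar, hence homogeneous. As $\mu$ is locally finite, $X$ is log terminal.

Finally, on annuli of $M_i$ there are functions converging uniformly to $\mathsf r^2/2$ whose Hessians approach the metric in $L^2$ \cite{CC}. In the charts of (B) this gives $\omega_i\to\omega:=dd^c\mathsf r^2/2$. The uniform convergence of the potentials gives $\omega^m=m!\,\mu$ there. The set $X\setminus\mathcal U$ is closed and pluripolar, and $\mathsf r$ is continuous. So $\mathsf r^2$ is plurisubharmonic on $X$ and the equation holds on $X_\reg$. By (\ref{grad}), locally $\omega\ge c\,dd^c|z|^2$, and the equation then bounds $\omega$ from above. By \cite{W} and the Schauder estimates, $\omega$ is smooth on $X_\reg$. Now (E) applies.
\end{proof}

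\section{The proof of Theorem \ref{main}}

Let $d_1(X)\le d_2(X)\le\cdots$ be the positive degrees on $X$, repeated according to multiplicity. On $M$ define
$$
\lambda_k(r)=\inf_E\ \sup_{0\ne f\in E}\ \log_2\frac{\|f\|_{2r}}{\|f\|_r},
$$
where $E$ ranges over the $k$-dimensional spaces of holomorphic functions on $B(2r)$ that vanish at $o$. On $X$ the same expression equals $d_k(X)$. Lemma \ref{lift} gives $\limsup\lambda_k(r_i)\le d_k(X)$. Taking limits of $\|\cdot\|_{r_i}$-orthonormal bases of nearly optimal spaces gives the opposite inequality for the lower limit. The sequences $r_i$ and $2r_i$ have the same cone, so
\begin{equation}\label{lam}
\lambda_k(r_i)\to d_k(X),\qquad\lim_{r\to\infty}\big(\lambda_k(2r)-\lambda_k(r)\big)=0 .
\end{equation}

Let $H$ be a limit of the maps in (A), defined on $B(2)\subset X$. Its part of degree larger than $d$ has norm $\|\cdot\|_{3/2}$ at most $(3/4)^d$. The mean value inequality passes to $X$ by Lemma \ref{lift}. So this part is smaller than $c_0/2$ on $\overline{B(1)}$ once $d\ge d_*$, where $d_*=d_*(m,v)$. Consequently, if $d\ge d_*$ and $F$ is a $\|\cdot\|_1$-orthonormal basis of the span of the functions with degree in $(0,d]$, then
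\begin{equation}\label{low}
|F|\ge\tfrac12c_0\,\mathsf r^d\qquad\text{on }\overline{B(1)}\subset X .
\end{equation}

The following relative monotonicity is the key step. A radius is {\it dyadic} if it is a power of $2$.

\begin{proposition}\label{mono}
Fix $k\ge1$, $d\ge\max(d_*,1)$ and $\epsilon>0$. There are $r_0,\theta,C>0$ with the following property. Suppose that $r_0\le r\le R$ are dyadic, and that
\begin{equation}\label{gap}
\lambda_k(s)\le d-\epsilon,\qquad\lambda_{k+1}(s)\ge d+\epsilon
\end{equation}
for every dyadic $s\in[r,R]$. Then $\mathfrak m(r,\theta)\le CR^{2-2m}\int_{B(R)}\mathcal S\,d\mu$.
\end{proposition}

\begin{proof}
We first recall the three-annulus argument of \cite{DS}. Suppose $s$ is large and satisfies (\ref{gap}), and $f$ is holomorphic on $B(2s)$ with $\|f\|_{2s}\le2^d\|f\|_s$. Then $\|f\|_s\le2^d\|f\|_{s/2}$. Otherwise we obtain a function on a cone with $\|f\|_1=1$, $\|f\|_2\le2^d$ and $\|f\|_{1/2}\le2^{-d}$. Its homogeneous components satisfy $\sum(4^{\lambda-d}+4^{d-\lambda})\|f_\lambda\|_1^2\le2$. So $f$ has degree $d$, contrary to (\ref{lam}) and (\ref{gap}).

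By the definition of $\lambda_k(R)$ and induction, there is therefore a $k$-dimensional space $E$ of holomorphic functions on $B(2R)$, vanishing at $o$, such that
\begin{equation}\label{doub}
\|f\|_{2s}\le2^d\|f\|_s\qquad\text{for all $f\in E$ and all dyadic }s\in[r,R].
\end{equation}
Let $F_s$ be any $\|\cdot\|_s$-orthonormal basis of $E$. By (\ref{grad}) there is $C_1=C_1(m,k,d)\ge1$ with
\begin{equation}\label{up}
|\nabla F_s|\le C_1/s\qquad\text{on }B(s).
\end{equation}

Let $t\in(0,1)$, to be fixed below. If $r_0$ and a dyadic number $K$ are large, then for all dyadic $s\in[r,R/K]$,
\begin{equation}\label{low2}
|F_s|\ge c_0/4\ \text{ on }\p B(s),\qquad|F_s|\ge c_0t^d/4\ \text{ on }\p B(ts).
\end{equation}
Indeed, take counterexamples with $s\to\infty$ and $R/s\to\infty$. By (\ref{doub}), $F_s$ converges on a whole cone to $k$ orthonormal functions which vanish at the vertex and have growth at most $d$. By (\ref{gap}) they are a basis of the space of such functions. This contradicts (\ref{low}).

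Put $R'=R/K$ and $L=\log(R'/r)$. If $L$ is bounded above, the proposition follows from (\ref{mS}), so we assume that $L$ is large. Choose a basis $f_1,\dots,f_k$ of $E$ which is orthonormal for $\|\cdot\|_r$ and orthogonal for $\|\cdot\|_{R'}$. Write $\|f_j\|_{R'}=e^{\delta_jL}$. Then $\delta_j\le d$ by (\ref{doub}), and $\delta_j\ge1/2$ by (\ref{up}) and $f_j(o)=0$. Set
$$
\psi=\max_j\ \delta_j^{-1}\log|f_j|,\qquad F=\big(e^{-\delta_1L}f_1,\dots,e^{-\delta_kL}f_k\big).
$$
Since $\psi-L=\max_j\delta_j^{-1}\log|F_j|$, the plurisubharmonic function $\psi$ is controlled at both ends. By (\ref{up}) and (\ref{low2}) there is $A$, independent of $t$, such that
\begin{align*}
\psi&\ge-A\ \text{ on }\p B(r),&\psi&\le A+d^{-1}\log\theta\ \text{ on }B(\theta r)\quad(\theta\le1),\\
\psi&\le L+A\ \text{ on }\p B(R'),&\psi&\ge L-A+2d\log t\ \text{ on }\p B(tR').
\end{align*}
Fix $\theta$ so that $\psi<-A-2$ on $B(\theta r)$. Let $\Phi$ be a competitor for $\mathfrak m(r,\theta)$, and define
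$$
\psi_0=|\Phi|^2-A-2,\qquad\psi_1=\frac{|F|^2}{2C_1^2t^2}+L-A+2d\log t-1 .
$$
Then $\psi_0>\psi$ on $B(\theta r)$, $\psi_0<\psi$ on $\p B(r)$, and $\psi_1<\psi$ on $\p B(tR')$. Fix $t$ so small that $\psi_1>\psi$ on $\p B(R')$.

Define $\Psi$ to be $\max(\psi_0,\psi)$ on $B(r)$, $\psi$ on $B(tR')\setminus B(r)$, and $\max(\psi,\psi_1)$ on $B(R')\setminus B(tR')$. This function is plurisubharmonic. After taking its maximum with a very negative constant, it is bounded, equals $\psi_0$ on $B(\theta r)$, and equals $\psi_1$ near $\p B(R')$. The Ricci form is closed and nonnegative, so Stokes' theorem gives
$$
\int_{B(\theta r)}\Ric\wedge(dd^c|\Phi|^2)^{m-1}\le\int_{B(R')}\Ric\wedge(dd^c\Psi)^{m-1}=\int_{B(R')}\Ric\wedge(dd^c\psi_1)^{m-1}.
$$
By (\ref{up}), $dd^c\psi_1$ is at most $CR^{-2}$ times the K\"ahler form. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
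Let $\widetilde o$ be a lift of $o$ to the universal cover, and let $n$ be the number of deck transformations that move it by at most $2r$. A point of $B_o(r)$ has at most $n$ lifts in $B_{\widetilde o}(r)$, and $nV_o(r)\le V_{\widetilde o}(3r)\le3^{2m}V_{\widetilde o}(r)$. So (\ref{decay}) passes to the cover, and we may assume that $M$ has maximal volume growth.

Choose dyadic $R_i\to\infty$ with $R_i^{2-2m}\int_{B(R_i)}\mathcal S\to0$, and let $X_0$ be the corresponding cone. Its degrees $d_k^0$ are algebraic by (\ref{mS}) and Lemma \ref{alg}. Choose $k$ with $\max(d_*,1)\le d^0_k<d^0_{k+1}$, and write $d_k^0=d-2\epsilon$, $d_{k+1}^0=d+2\epsilon$. The function
$$
\delta(s)=\max\big\{|\lambda_k(s)-d_k^0|,\ |\lambda_{k+1}(s)-d_{k+1}^0|\big\}
$$
satisfies $\delta(R_i)\to0$. Fix a transcendental number $\delta_0\in(0,\epsilon)$. Let $r_i\ge r_0$ be the smallest dyadic radius such that $\delta(s)\le\delta_0$ for all dyadic $s\in[r_i,R_i]$. Then (\ref{gap}) holds on this interval.

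Suppose that $r_i\to\infty$ along a subsequence, with cone $X$. Since $\delta(r_i/2)>\delta_0$, (\ref{lam}) gives
$$\max\big\{|d_k(X)-d_k^0|,\ |d_{k+1}(X)-d_{k+1}^0|\big\}=\delta_0 .$$
But $\mathfrak m(r_i,\theta)\to0$ by Proposition \ref{mono}, so the left side is algebraic by Lemma \ref{alg}. This is a contradiction.

Hence the $r_i$ are bounded, and Proposition \ref{mono} gives $\mathfrak m(r,\theta)=0$ for every large dyadic $r$. For the map $H$ of (A), the form $dd^c|H|^2$ is positive definite on a dense set. Therefore $\Ric=0$ on $B(\theta r)$. Letting $r\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cone}]
Let $M_i$ converge to the Ricci flat cone. By \cite[Theorem 1.1]{JL} and scaling, $\int_{B_x(s)}\mathcal S\le C(m,v)s^{2m-2}$ for all $x$ and $s$. So a limit of the measures $\mathcal S\,d\mu$ on $M_i$ gives no mass to the set of codimension four.

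Near any other point use a chart of (B). There $\mu=e^{-h_\infty}d\lambda$ with $h_\infty$ pluriharmonic. As in Lemma \ref{alg}, the volume forms of $M_i$ are $e^{-h_i}d\lambda$, and $h_i\to h$ in $L^1_{\rm loc}$ with $h$ plurisubharmonic. Fatou's lemma gives $h\ge h_\infty$, and then \cite{DK} gives $h=h_\infty$. Thus $dd^ch_i\to0$. The $\omega_i$ have bounded potentials, so $dd^ch_i\wedge\omega_i^{m-1}\to0$ by the Chern--Levine--Nirenberg inequality. Hence (\ref{decay}) holds, and Theorem \ref{main} applies.
\end{proof}

\section{A descent estimate for toric solutions}

From now on $m=3$, and $c,C$ denote positive absolute constants. On $\C^3$, {\it invariant} means depending only on $|w_1|,|w_2|,|w_3|$. An invariant plurisubharmonic function $\varphi$ is a convex function of $x_i=\log|w_i|^2$, and $\det D_x^2\varphi=e^{\sum x_i}\det(\varphi_{i\bar j})$.

We use two classical estimates. The first is Pogorelov's (see \cite[Chapter 4]{Gu}). Let $\psi$ be a smooth convex function on a bounded convex domain which vanishes on the boundary, and let $\det D^2\psi=e^G$. If $|\psi|,|\psi_1|,|G_1|,|G_{11}|\le\Gamma$ with $\Gamma\ge2$, then
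\begin{equation}\label{pog}
|\psi|\,\psi_{11}\le\Gamma^C .
\end{equation}
This follows from the maximum principle for $|\psi|\psi_{11}\exp(\psi_1^2/2\Gamma^2)$, and the size of the domain does not enter.

The second is the $L^2$ stability estimate \cite{CP}. If continuous plurisubharmonic functions $\varphi_1,\varphi_2$ on the closure of a bounded domain $\Omega\subset\C^3$ have Monge--Amp\`ere densities $f_1,f_2$, then
\begin{equation}\label{stab}
\sup_\Omega|\varphi_1-\varphi_2|\le\sup_{\p\Omega}|\varphi_1-\varphi_2|+C\operatorname{diam}(\Omega)\,\|f_1-f_2\|_{L^2}^{1/3}.
\end{equation}

\begin{lemma}\label{reg}
Let $\varphi$ be smooth, invariant and strictly plurisubharmonic on a complete Reinhardt domain in $\{|w|\le\Gamma\}$, where $\Gamma\ge2$. Suppose $\det(\varphi_{i\bar j})=e^{-F}$ with $F$ plurisubharmonic, and put $y=\nabla_x\varphi$. Assume that $\{\varphi\le h\}$ is compact, and that $h-\varphi$, $|y|$, $e^{|F|}$, $|\nabla_xF|$, $|D_x^2F|$ are at most $\Gamma$ on it. Let $z$ be a point with $\varphi(z)<h-1/\Gamma$ such that $|y-y(z)|\ge1/\Gamma$ on $\{\varphi=h-1/\Gamma\}$.

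Then $\Gamma^{-C}\le(\varphi_{i\bar j})\le\Gamma^C$ on the Euclidean ball of radius $\Gamma^{-C}$ about $z$. If $F=0$, then also $|\varphi_{i\bar jk}|\le\Gamma^C$ there.
\end{lemma}

\begin{proof}
The function $\varphi-h-\epsilon\sum(x_i-2\log\Gamma)$ is negative on a bounded set. Apply (\ref{pog}) to it and let $\epsilon\to0$. This gives $D_x^2\varphi\le\Gamma^C$ on $\{\varphi\le h-1/\Gamma\}$. In the metric $dd^c\varphi$ we have $|\p y_i|^2=\varphi_{x_ix_i}$. So a geodesic ball of radius $\Gamma^{-C}$ about $z$ is relatively compact in that set.

The metric has $\Ric=dd^cF\ge0$. Applying (\ref{grad}) to the $w_i$ on this ball gives the lower bound for $(\varphi_{i\bar j})$, and the determinant gives the upper bound. In particular the ball contains a Euclidean ball of radius $\Gamma^{-C}$.

If $F=0$, the squared norm $Q$ of the Christoffel symbols is subharmonic by Calabi's identity (see \cite{PSS}), and $Q\le\Gamma^C\Delta\sum|\p w_i|^2$. Integration against a cut-off function and the mean value inequality give $Q\le\Gamma^C$.
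\end{proof}

Let $q_0(x)=x_3$ on $\R^3$, let $\ell$ be a linear form independent of $q_0$, and put $q=q_0-\ell$. Fix a smooth convex function $\chi$ with $\chi(s)=0$ for $s\le-1$ and $\chi(s)=s$ for $s\ge1$. We want to solve
\begin{equation}\label{MA}
\det D^2\phi=e^G,\qquad G(x)=q_0(x)-\chi(\ell(x)).
\end{equation}
We work with the Legendre transform $u(y)$, a lower semicontinuous convex function which is infinite outside a closed convex set $P$. We say that $u$ is a {\it solution in $U$} if $\int_{\p u(E)}e^Gdx=|E|$ for all Borel sets $E\subset U\cap P$.

A {\it frame} $(p,a,t)$ consists of a point $p\in P$, a number $t>0$, and a basis $a=(a_1,a_2,a_3)$ with $q(a_i)=1$ and $\ell(a_i)\ge0$. Put $\Lambda(a)=\sum\ell(a_i)$. The frame has coordinates $y_i=\langle y-p,a_i\rangle/t$, and $|\cdot|$ denotes the maximum norm in these coordinates. A {\it slope} for the frame is a vector $b$ with $e^{q(b)}=t^3(\det a)^{-2}$. Given a slope, write
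$$
x=b+\sum x_ia_i,\qquad\widetilde u=t^{-1}\big(u(y)-u(p)-\langle y-p,b\rangle\big).
$$
In these coordinates $\widetilde u$ is a solution for the density $\theta e^{\sum x_i}$, where $0<\theta\le1$, and $\theta=1$ wherever $\ell(b)+\sum x_i\ell(a_i)\ge1$.

The flat metric of $\C^3$ corresponds to $u_0=\sum(y_i\log y_i-y_i)$. Call $u$ {\it flat} in the frame, with slope $b$, if it is a solution in $\{|y|\le4\}$ and
$$
[0,4]^3\subset P\subset[-\epsilon_0,\infty)^3,\qquad|\widetilde u-u_0|\le\epsilon_0\ \text{ on }[0,4]^3 .
$$
The small absolute constant $\epsilon_0$ is fixed by the next lemma.

\begin{lemma}\label{flat}
If $u$ is flat in a frame, then
\begin{enumerate}
\item[(i)] on $P\cap\{|y|\le1\}$, both $\int e^{|\nabla\widetilde u|/4}dy$ and the $C^{1/2}$ norm of $\widetilde u$ are at most $C$;
\item[(ii)] $\widetilde u(y)+\widetilde u(y')-2\widetilde u(\frac{y+y'}2)\ge10^{-3}$ whenever $y,y'\in P$, $|y'|\le\frac12$ and $|y-y'|\ge\frac18$.
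\end{enumerate}
\end{lemma}

\begin{proof}
Let $|y|\le1$ and $x=\nabla\widetilde u(y)$. The points $y+(1,1,1)\pm\frac12e_i$ lie in $[\frac14,\frac52]^3$, where $\widetilde u$ has bounded subgradients. Monotonicity of the gradient gives $\sum x_j+\frac12|x|\le C$. On this region $e^{|x|/4+\sum x_j}\le Ce^{-|x|/4}$. The equation and Morrey's inequality now give (i).

The expression in (ii) is nondecreasing along rays from $y'$, so we may assume $|y-y'|=\frac18$. For $u_0$ on $[0,1]^3$ it is then at least $1/256$. By (i) it changes by at most $C\epsilon_0^{1/2}$ on passing to $\widetilde u$.
\end{proof}

The next result carries flatness to a smaller scale, possibly with a different basis. Its proof follows the perturbation method of Caffarelli \cite{Ca}. Put $\gamma_*=10^{-4}$.

\begin{proposition}\label{descent}
There is a large absolute constant $C_0$ with the following property. Let $u$ have a finite Legendre transform and be flat in $(0,a,t)$ with slope $b$. Let $0<\gamma\le\gamma_*$ and $\vartheta=e^{-C_0/\gamma}$, and let $(p,a',\gamma t)$ be a frame whose basis lies in the cone spanned by $a$. Assume that
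\begin{enumerate}
\item[(a)] in the first frame, $|p|\le\frac12$ and the cube $[0,1]^3$ of the second frame lies in $P\cap\{|y|\le1\}$;
\item[(b)] in the second frame, $P\subset[-\vartheta^{C_0},\infty)^3$;
\item[(c)] $\ell(b)\ge1+2C_0^2\Lambda(a')/\gamma$.
\end{enumerate}
Then $u$ is flat in $(p,a',\vartheta t)$ with a slope $b-\sum\beta_ia_i'$, where $C_0/2\gamma\le\beta_i\le2C_0/\gamma$.
\end{proposition}

\begin{proof}
Constants $C$ do not depend on $C_0$. Work in the second frame, with the slope of the form $b+\lambda\sum a_i'$. By (a), $\gamma^3/8\le|\det a'/\det a|\le1$, so $|\lambda|\le C\log(1/\gamma)$. Put $A=C/\gamma$ and $\delta=\vartheta^{C_0}$. Then $|\widetilde u|\le A$ on $[0,1]^3$ by Lemma \ref{flat}(i). By (c), $\theta=1$ when all $x_i\ge\log\delta$.

Suppose that $y$ maximizes $g(y)=\langle x,y\rangle-\widetilde u(y)$ on a convex subset of $P$ containing $0$, and that $g(y)<2$. Then $\widetilde u(y)-2\widetilde u(y/2)=2g(y/2)-g(y)<2$. By Lemma \ref{flat}(ii), $y$ is within $\frac18$ of $p$ in the first frame. Thus
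\begin{equation}\label{near}
|y|\le A,\quad\text{and $u$ is a solution near $y$.}
\end{equation}

Let $\phi(x)$ and $\widehat\phi(x)$ be the maxima of $g$ on $P$ and on $P\cap[0,\infty)^3$. The function $\widehat\phi$ is continuous, invariant and plurisubharmonic on $\C^3$. It vanishes at $w=0$, and $\widehat\phi\ge\max(0,x_i-A)$. So $\Omega=\{\widehat\phi<1\}$ has diameter at most $e^{CA}$. By (\ref{near}), the complex Monge--Amp\`ere density $\widehat\theta$ of $\widehat\phi$ in $\Omega$ lies in $[0,1]$. It equals $\theta$ where $\nabla\phi$ has positive entries.

If $y\in P$, then $(1-\delta)y+\delta(1,1,1)\in P\cap[0,\infty)^3$. Hence $\widehat\phi\ge(1-\delta)\phi+\delta(\sum x_i-A)$. So $\phi<2$ at the points of $\Omega$ with all $x_i\ge\log\delta$. At those among them where $\widehat\theta\ne1$, the gradient $\nabla\phi$ lies in $[-\delta,A]^3\setminus(0,\infty)^3$, a set of measure at most $CA^2\delta$. By the equation, $\widehat\theta=1$ outside a subset of $\Omega$ of volume $e^{CA}\delta$.

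Choose a smooth strictly pseudoconvex complete Reinhardt domain between $\{\widehat\phi\le1-\delta\}$ and $\Omega$. Solve $\det(\varphi_{i\bar j})=1$ on it with boundary value $1$ \cite{CKNS}. By (\ref{stab}),
$$|\varphi-\widehat\phi|\le e^{CA}\delta^{1/6}.$$
We check the hypotheses of Lemma \ref{reg} with $h=\frac12$, $z=0$ and $\Gamma=e^{CA}$.

Since $\widehat\phi$ is $CA$-Lipschitz in $x$ on $\Omega$, convexity gives $|\nabla_x\varphi|\le CA$ on $\{\varphi\le\frac12\}$. Comparing $\widehat\phi$ with a constant in (\ref{stab}) shows that $\{\widehat\phi<\frac18\}$ has volume at least $e^{-CA}$. Being a complete Reinhardt domain of diameter at most $e^{CA}$, it contains a polydisc of radius $e^{-CA}$. So from any point with $\frac14\le\varphi\le\frac12$, the function $\varphi$ drops by $\frac1{10}$ when all $x_i$ are decreased by $CA$. By convexity $|\nabla_x\varphi|\ge c/A$ at such a point, while $y=0$ at $w=0$.

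Lemma \ref{reg} and the invariance now give, for $|w|\le e^{-CA}$,
$$
\Big|\widehat\phi-\sum\lambda_i|w_i|^2\Big|\le e^{CA}\big(|w|^3+\delta^{1/6}\big),\qquad\lambda_1\lambda_2\lambda_3=1,\quad|\log\lambda_i|\le CA .
$$
Translate each $x_i$ by $\log(\vartheta/\gamma\lambda_i)$ and multiply $\widehat\phi$ by $\gamma/\vartheta$. For large $C_0$ the result is within $\epsilon_0$ of $\sum e^{x_i}$ on $\{\max x_i\le3\}$. Hence its Legendre transform is within $\epsilon_0$ of $u_0$ on $[0,4]^3$. The new slope has $\beta_i=C_0/\gamma+O(A)$. The remaining conditions for flatness follow from (a) and (b).
\end{proof}

\section{The proof of Theorem \ref{example}}

Taking the product with $\C^{m-3}$ changes the averages and the volume ratios by bounded factors. So it suffices to treat $m=3$.

We start with the combinatorial data. Consider lattice triangles $T_0\subset T_1\subset\cdots$ in the plane $\{q_0=1\}$ on which $0\le\ell<1$. Dividing each vertex of $T_j$ by its value of $q$ gives a basis $a_j=(a_{j,1},a_{j,2},a_{j,3})$. Put $\Lambda_j=\Lambda(a_j)$ and
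$$
\mathsf C_j=\{y:0\le\langle y,a_{j,i}\rangle\le1,\ i=1,2,3\},\qquad N_j=\max_{i,\ y\in\mathsf C_j}|\langle y,a_{j+1,i}\rangle|\ge1 .
$$
Since $\ell/\Lambda_j\in\mathsf C_j$, we have $\Lambda_{j+1}\le3N_j\Lambda_j$.

\begin{lemma}\label{tri}
One can choose $\ell$ and the $T_j$ so that $\Lambda_j\ge1$ for all $j$, and the following holds for odd $j$.
\begin{enumerate}
\item[(i)] $a_{j+1,i}=a_{j,i}$ for $i=1,2$, and $a_{j,3}$ is a convex combination of the $a_{j+1,i}$ whose last coefficient is $1/N_j$.
\item[(ii)] There is $\Gamma_j\ge1$ such that the coordinates, in the basis $a_{j+1}$, of any lattice point $v\in T_{j+1}$ with $v_3>0$ satisfy $\max(v_1,v_2)\le\Gamma_j\min(v_1,v_2)$.
\item[(iii)] $\ell(a_{j,1})+\ell(a_{j,2})+\Lambda_j\Gamma_j^2/N_j\le1/j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with any $T_0$ and a form independent of $q_0$ with values in $(\frac12,1)$ on $T_0$. At each stage we have a form, and a small neighborhood of it in whose interior all later neighborhoods must lie.

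Suppose $j$ is odd and the current form has values in $[0,1)$ on $T_{j-1}$. In its neighborhood choose $\ell'=\lambda/n$ with $0<\ell'<1-1/n$ on $T_{j-1}$, where $\lambda$ is integral and its first two coefficients are coprime. Each line $\{\ell'=i/n\}$, $i\in\Z$, of the plane contains infinitely many lattice points. Pick lattice points $v$ and $v'$ with $\ell'(v)=1-1/n$ and $\ell'(v')=1$. Then pick lattice points $e,e'$ on $\{\ell'=0\}$, far away in opposite directions, with $e-v'$ and $e'-v'$ primitive.

Let $T_j$ and $T_{j+1}$ have vertices $e,e',v$ and $e,e',v'$. Then $T_{j-1}\subset T_j$, and $v$ is interior to $T_{j+1}$, which gives (i). Every lattice point of $T_{j+1}$ off the edge $ee'$, other than $v'$, is interior.

Now replace $\ell'$ by $(1-\beta)\ell'$. This form vanishes at $e$ and $e'$. As $\beta\to0$ we have $N_j\to\infty$, while $\Lambda_j$ and the best constant $\Gamma_j$ in (ii) stay bounded. Fix $\beta$, and then the next neighborhood, so small that (iii) holds and $\ell<1$ on $T_{j+1}$ for all forms $\ell$ in it. The limit form has the required properties.
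\end{proof}

Let $K$ be a large absolute constant, chosen after $C_0$, and put $\vartheta_*=e^{-C_0/\gamma_*}$. Given a large $s_0$ and positive integers $n_j$, define $t_j$ and $s_{j+1}$ by
$$
s_{j+1}=KN_jt_j,\qquad e^{-C_0KN_j}s_{j+1}=\vartheta_*^{-n_j}s_j .
$$
The convex function $g_j(v)=\max_{y\in\mathsf C_j}\langle-y,v\rangle$ is zero on $T_j$ and positive on the rest of the plane. Letting $v$ range over the lattice points of $\bigcup T_j$, set
$$
c_v=\sum_jt_jg_j(v)+\|v\|^2+\eta_v,\qquad P=\{y:\langle y,v\rangle\ge-c_v\text{ for all }v\}.
$$
Here $\|\cdot\|$ is the Euclidean norm, and the $\eta_v\in[0,\frac12]$ are chosen last so that the $c_v$ are linearly independent over $\mathbb Q$.

Let $E_j$ be a bound for $(c_v-t_jg_j(v))/q(v)$ at the vertices $v$ of $T_{j+1}$. It can be taken independent of $n_j,n_{j+1},\dots$. Choose the $n_j$ inductively, so large that
\begin{equation}\label{large}
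n_j>K^2N_j^2,\qquad t_j\ge N_jE_j+e^{C_0^2KN_j}s_j .
\end{equation}
We also require that the sets $\{|y|\le30\}$ of the frames $(0,a_j,s_j)$ increase to $\R^3$, and that the inequalities with $v\notin T_j$ are strict on the $j$-th of these sets. Two further lower bounds for the $s_j$, depending only on $\varepsilon$ and the data of Lemma \ref{tri}, will be imposed below. By construction,
\begin{equation}\label{incl}
t_j\mathsf C_j\subset P\subset\{y:\langle y,a_{j,i}\rangle\ge-2s_j/K,\ i=1,2,3\}.
\end{equation}

The set $P$ is locally a polyhedron, contains no line, and has $0$ in its interior. The normals $v$ that are active at a point are linearly independent, by the choice of the $\eta_v$. Because of the term $\|v\|^2$, their convex hull contains no other lattice point. By Pick's theorem the normals at a vertex form a basis of $\Z^3$. So the normal fan of $P$ defines a smooth toric threefold.

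Call the frames $(0,a_j,\vartheta_*^{-i}s_j)$, $0\le i\le n_j$, {\it marked}.

\begin{proposition}\label{sol}
There is an Aleksandrov solution $\phi$ of (\ref{MA}) on $\R^3$ whose Legendre transform $u$ has domain $P$ and is flat in every marked frame. Its slope in $(0,a_{j+1},s_{j+1})$ satisfies $\ell(b)\ge n_j\Lambda_j$.
\end{proposition}

\begin{proof}
List the marked frames in increasing order as $\mathcal F_0,\mathcal F_1,\dots$. By (\ref{large}) and (\ref{incl}), hypotheses (a) and (b) of Proposition \ref{descent} hold for the passage from $\mathcal F_\nu$ to $\mathcal F_{\nu-1}$. The parameter is $\gamma=\gamma_*$ if the basis does not change, and $\gamma=1/KN_j$ if it changes from $a_{j+1}$ to $a_j$. Let $\mu_\nu$ be the corresponding value of $\Lambda(a')/\gamma$, and put $\mu_0=\mu_1$. The number $\mu_\nu$ bounds $\Lambda$ for both frames, and $\mu_\nu\le KN_j\Lambda_j$ when $\mathcal F_\nu$ has basis $a_{j+1}$.

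Let $\sigma_\nu(u)$ be the mean of $\ell(\nabla u)$ over the cube $[1,2]^3$ of $\mathcal F_\nu$. If $u$ is flat in $\mathcal F_\nu$ with slope $b$, then $|\sigma_\nu-\ell(b)|\le\mu_\nu$. If moreover $\sigma_\nu\ge K\mu_\nu$, then (c) holds. In that case $u$ is flat in $\mathcal F_{\nu-1}$, and
\begin{equation}\label{incr}
\mu_\nu\le\sigma_\nu-\sigma_{\nu-1}\le3C_0\mu_\nu .
\end{equation}

We first construct approximate solutions. Fix $n$ with $\mathcal F_n=(0,a_j,s_j)$. For $k\ge K/2$ take a slope $b$, depending continuously on $k$, with $\ell(b)=k\mu_n$. In the coordinates of this frame, let $\widetilde u$ be the Brenier potential \cite{Br}, with $\widetilde u(0)=0$, which transports Lebesgue measure on $P\cap\{\sum y_i\le15\}$ to $\theta e^{\sum x_i}dx$ on $W=\{\sum e^{x_i}\le\lambda\}$. The number $\lambda$ is determined by the equality of masses.

Away from $\{\sum y_i=15\}$, the outer normals of the source have nonpositive entries. So the whole subdifferential there lies in the convex set $W$, and the corresponding function $u_k$ is a solution in $\{|y|\le4\}$. Also $\theta=1$ when all $x_i\ge-K/3$. By (\ref{incl}), as $K\to\infty$ both measures converge, uniformly in $j$ and $k$, to those whose Brenier potential is $u_0$. The potentials are equicontinuous, because their gradients are bounded in every $L^p$, $p<\infty$. By uniqueness, $u_k$ is flat in $\mathcal F_n$ if $K$ is large, and it depends continuously on $k$.

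Now consider the conditions
\begin{equation}\label{cond}
\sigma_\nu(u_k)\ge K\mu_\nu,\qquad0\le\nu\le n .
\end{equation}
They fail for $k=K/2$. They hold for large $k$, by downward induction using (\ref{incr}). Take the least $k$ for which they hold. Then $u_k$ is flat in $\mathcal F_0,\dots,\mathcal F_n$, and one of the conditions is an equality. By (\ref{incr}), $\sigma_\nu$ is strictly increasing, and $\sigma_\nu\ge n_j\Lambda_j>K\mu_\nu$ whenever $\mathcal F_\nu$ has a basis $a_{j+1}$. So the equality is $\sigma_0=K\mu_0$.

Thus $\ell(b)$ and $q(b)$ are bounded in $\mathcal F_0$, independently of $n$. Equation (\ref{MA}) is invariant under translations along $\ker\ell\cap\ker q$, so we may assume that $b$ itself is bounded. The slopes in each $\mathcal F_\nu$ are then bounded as well. By Lemma \ref{flat}(i), a subsequence converges as $n\to\infty$, locally uniformly on $P$, to a function $u$.

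Put $|y|_0=\max_i|\langle y,a_{0,i}\rangle|$. If $y\in P$ lies on $\{|y|=1\}$ in the frame $(0,a_j,s_j)$, then $|y|_0\le s_j$. By Lemma \ref{flat}(ii), the ratio $u_k(y)/|y|_0$ increases by at least $10^{-3}$ between $y/2$ and $y$. So the approximations are uniformly superlinear, and their Legendre transforms converge locally uniformly to a solution $\phi$ on $\R^3$. Flatness and the increments of the slopes pass to the limit, and the latter give $\ell(b)\ge n_j\Lambda_j$.
\end{proof}

A vertex $p$ of $P$ with normals $v_1,v_2,v_3$ gives a chart $\C^3$ of the toric threefold, in which $x=\sum\log|w_i|^2\,v_i$. The function $\phi_p=\phi-\langle p,x\rangle$ is a continuous plurisubharmonic exhaustion of this chart. Since $q_0(v_i)=1$, its Monge--Amp\`ere density is $e^{-F}$ with $F=\chi(\ell(x))$. As $\ell(v_i)\ge0$, the function $F$ is smooth and plurisubharmonic.

Let $M$ be the open set where these potentials are smooth and strictly plurisubharmonic, with the metric $dd^c\phi_p$. It has
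$$\Ric=dd^c\chi(\ell(x))\ge0,$$
and $y=\nabla\phi$ extends to $M$ as the moment map.

\begin{lemma}\label{complete}
The map $y:M\to P$ is proper and surjective. The manifold $M$ is connected, complete and not Ricci flat.
\end{lemma}

\begin{proof}
Fix $y_0\in P$ and a vertex $p$ of the smallest face containing it. Use coordinates in which $p=0$ and $P\subset[0,\infty)^3$. Near $y_0$ the two sets coincide. So there are $\epsilon>0$ and $C'$ such that $\phi_p\ge(1+\epsilon)\langle y,x\rangle-C'$ for all $y\in[0,\infty)^3$ with $|y-y_0|\le3\epsilon$.

As in Proposition \ref{descent}, approximate $\phi_p$ uniformly by smooth solutions $\varphi$ of $\det(\varphi_{i\bar j})=e^{-F}$ on domains increasing to $\{\phi_p<h\}$. For the above $y$ we have
$$\varphi-\langle y,x\rangle\ge\frac\epsilon{1+\epsilon}\phi_p-C'-1 .$$
Take $h$ large. If $y$ has positive entries, the left side attains its minimum, at the only point $x$ with $\nabla\varphi=y$. Comparison with $x=0$ shows that this point lies in $\{\phi_p\le h-3\}$.

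Lemma \ref{reg}, at the level $h-1$, therefore applies uniformly at the points with $|y-y_0|\le\epsilon$. In the limit, $(\phi_p)_{i\bar j}$ has two-sided bounds on a ball of fixed radius about a point of the compact set $\{\phi_p\le h-3\}$ lying over $y$. There $\phi_p$ is smooth by \cite{W}, and by strict convexity no other orbit lies over $y$. This proves properness, surjectivity and connectedness. The set $\nabla u(\operatorname{int}P)$ has full measure in $\R^3$, so $\chi''(\ell(x))\not\equiv0$ on $M$.

For completeness, work in the frame $(0,a_j,s_j)$, and let $y_0\in\operatorname{int}P$ with $|y_0|\le\frac12$. The rescaled function $\widetilde\phi-\langle y_0,x\rangle+\widetilde u(y_0)$ is less than $10^{-3}$ on a bounded set. On this set $|y-y_0|<\frac18$ by Lemma \ref{flat}(ii), so the function is smooth there by properness. Then (\ref{pog}) gives $|\nabla y_i|^2\le(2+\Lambda_j)^C/s_j$ over $y_0$. Hence the orbit over $0$ has distance at least $c\sqrt{s_j}(2+\Lambda_j)^{-C}$ from the boundary of the compact set $\{|y|\le\frac12\}$. We require the $s_j$ to be so large that this tends to infinity.
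\end{proof}

Fix $o\in M$ over $y=0$. The moment map sends the volume of $M$ to a constant multiple of Lebesgue measure on $P$.

\begin{lemma}\label{balls}
Suppose that $u$ is flat in a frame $(p,a,t)$ in which the origin has coordinates $y^o$ with $|y^o|\le\frac12$. Suppose also that $\sqrt t$ exceeds the diameter of the orbit of $o$. Then for $R=c\sqrt t$,
$$B_o(R)\subset\{|y-y^o|\le\tfrac18\},\qquad V_o(R)\ge c'\,t^3/|\det a| ,$$
where $c'>0$ is another absolute constant.
\end{lemma}

\begin{proof}
Let $z$ lie over $y\in\operatorname{int}P$. The function $D_y=\phi-\langle y,x\rangle+u(y)$ is nonnegative and vanishes at $z$. It has positive logarithmic poles along the divisors, so $\Delta D_y\le3$ on $M$. By the heat kernel lower bound \cite{LY}, its mean over $B_z(r)$ is at most $Cr^2$. For two such points, volume doubling gives
$$u(y)+u(y')-2u\big(\tfrac{y+y'}2\big)=\min(D_y+D_{y'})\le C\,d(z,z')^2 .$$
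Together with Lemma \ref{flat}(ii), this proves the inclusion.

For $y\in[\frac14,\frac34]^3$ put $f(\lambda)=\widetilde u(y^o+\lambda(y-y^o))$. Convexity and Lemma \ref{flat}(i) give $|f'|\le C\lambda^{-1/2}$ on $(0,1]$. The horizontal lift of this segment has length at most $C\sqrt t\int_0^1\sqrt{f''}$. This is at most $C\sqrt t$, by the Cauchy--Schwarz inequality on dyadic intervals. So $B_o(C\sqrt t)$ contains the preimage of $[\frac14,\frac34]^3$. Volume comparison finishes the proof.
\end{proof}

Apply Lemma \ref{balls} to the frames $(0,a_j,s_j)$. For large $j$, volume comparison gives $V_o(r)\ge c\,r^6/|\det a_j|$ whenever $r\le\sqrt{s_j}$. We require $s_{j-1}$ to be so large that $\varepsilon(r)\le c/|\det a_j|$ for $r\ge\sqrt{s_{j-1}}$. This gives the volume bound in Theorem \ref{example}.

It remains to prove (\ref{decay}). Let $j$ be odd and large. Write $N=N_j$, $\Gamma=\Gamma_j$, $a=a_{j+1}$ and $Y_i=\langle y,a_i\rangle$. By Lemma \ref{tri}(i), $g_j(a_1)=g_j(a_2)=0$ and $g_j(a_3)=N-1$. So by (\ref{large}),
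\begin{equation}\label{outer}
Y_1,Y_2\ge-t_j/N,\qquad Y_3\ge-Nt_j\qquad\text{on }P .
\end{equation}
Conversely, a point with all $|Y_i|\le s_{j+1}$ belongs to $P$ if
\begin{equation}\label{inner}
Y_1,Y_2\ge0,\qquad Y_1+Y_2\ge2\Gamma t_j,\qquad Y_3\ge-(N-1)t_j .
\end{equation}
Indeed, only the normals $v\in T_{j+1}$ matter. If $v_3=0$, then $\langle y,v\rangle\ge0$. Otherwise Lemma \ref{tri}(ii) gives $\langle y,v\rangle\ge\langle y^*,v\rangle$, where $y^*\in t_j\mathsf C_j\subset P$ is the point with $Y=(t_j,t_j,-(N-1)t_j)$.

Let $p$ be the point with $Y=(2\Gamma t_j,2\Gamma t_j,-(N-1)t_j)$. Apply Proposition \ref{descent} to the frame $(0,a,s_{j+1})$ with this $p$, with $a'=a$, and with the absolute constant $\gamma$ for which $\vartheta=2/K$. Since $\Gamma/N\to0$, hypotheses (a) and (b) follow from (\ref{inner}) and (\ref{outer}). Hypothesis (c) follows from Proposition \ref{sol}. So $u$ is flat in $(p,a,t)$, where $t=2Nt_j$, with a slope satisfying
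\begin{equation}\label{narrow}
\ell(b)\ge n_j\Lambda_j-C\Lambda_{j+1}\ge1+4N\Lambda_{j+1}.
\end{equation}
In this frame $y^o=(-\Gamma/N,-\Gamma/N,\frac12-\frac1{2N})$.

Let $\zeta(y)$ be a cut-off function which equals $1$ on $\{|y-y^o|\le\frac18\}$, is supported in $\{|y-y^o|<\frac14\}$, and has bounded gradient. Put $\p_\ell=\sum\ell(a_i)\p/\p y_i$. We have $\mathcal S=\Delta\chi(\ell(x))$, and the differentials of the $x_i$ and of the $y_i$ are dual up to the factor $t$. Integration by parts and Lemma \ref{balls} therefore give, for $R=c\sqrt t$,
$$
\frac{R^2}{V_o(R)}\int_{B_o(R)}\mathcal S\,d\mu\le C\Big|\int_P\chi'\,\p_\ell\zeta\,dy\Big|\le C\Big|\int_P\p_\ell\zeta\,dy\Big|+C\Lambda_{j+1}\big|\{\ell(x)<1\}\cap\operatorname{supp}\zeta\big| .
$$
Where $\ell(x)<1$, (\ref{narrow}) forces $|\nabla\widetilde u|\ge4N$. By Lemma \ref{flat}(i), the last term is at most $CN\Lambda_je^{-N}$.

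The integral of $\p\zeta/\p y_3$ over the cylinder $\{Y_1,Y_2\ge0\}$ is zero. By (\ref{outer}) and (\ref{inner}), on the support of $\zeta$ this cylinder differs from $P$ by a set of measure at most $C\Gamma^2/N^2$. Since $\ell(a_3)\le N\Lambda_j$, we arrive at
$$
\frac{R^2}{V_o(R)}\int_{B_o(R)}\mathcal S\,d\mu\le C\Big(\ell(a_1)+\ell(a_2)+\frac{\Lambda_j\Gamma^2}N\Big)\le\frac Cj
$$
by Lemma \ref{tri}(iii). Letting $j\to\infty$ through odd values proves (\ref{decay}), and with it Theorem \ref{example}. \qed

\end{document}
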